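\documentclass[11pt]{article}
\usepackage[textwidth=480pt,textheight=660pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\leB}{\preceq_B}
\newcommand{\wt}{\operatorname{wt}}

\title{Pioneers and the divergence of the bubble diagram\\ for self-avoiding walk in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider strictly and weakly self-avoiding walk on $\Z^d$ with steps of bounded range. The bubble condition, that the critical two-point function is square summable, is the standard criterion for mean-field behaviour and has long been predicted to fail for $d\le4$. We prove that it fails for $d=3$ and $d=4$, with explicit rates of divergence. In particular, $\eta\le\frac12$ for $d=3$ and $\eta\le0$ for $d=4$. The main step is the inequality
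\[
\xi_\eps\le \eps^{-1/2}\exp\bigl(CB_\eps^{\,C}\bigr)
\]
between the correlation length and the bubble diagram at distance $\eps$ from criticality, valid for all $d\ge2$. We also prove that the bubble condition alone implies that the mean-square displacement after $n$ steps is of order $n$. The proofs adapt the pioneer method that Hutchcroft, Michta and Slade introduced for percolation. They use neither the lace expansion nor a small parameter in the model.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Introduction}

The upper critical dimension of self-avoiding walk is predicted to be four. The prediction has a precise form in terms of the \emph{bubble diagram}, the sum of the squares of the two-point function. Bovier, Felder and Fr\"ohlich \cite{BFF84} showed in 1984 that if this sum is finite at the critical point, then the susceptibility has its mean-field exponent $\gamma=1$. This \emph{bubble condition} is expected to hold for $d>4$ and to fail for $d\le4$; see \cite[Section~1.5]{MS93}.

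The first half of the prediction is well understood. Brydges and Spencer \cite{BS85} invented the lace expansion to study weakly self-avoiding walk for $d>4$, and Hara and Slade \cite{HS92} verified the bubble condition for the strictly self-avoiding nearest-neighbour walk for all $d\ge5$. Other approaches, for models with a small parameter, have recently been developed in \cite{DP24,DMPS26}.

Much less is known about the second half. The Simon--Lieb argument \cite{Sim80,Lie80} shows that the critical two-point function has mass at least of order one on the boundary of every box. This forces the bubble to diverge for $d\le2$, but not for $d=3,4$. For $d=4$, Bauerschmidt, Brydges and Slade \cite{BBS15} proved $|x|^{-2}$ decay, and hence divergence of the bubble, for the continuous-time weakly self-avoiding walk at small coupling. For the nearest-neighbour Ising and $\varphi^4$ models, Duminil-Copin and Panis \cite{DP25} proved divergence for $d=3,4$ using random currents and reflection positivity, tools which are not available here. To our knowledge the question has remained open for strictly self-avoiding walk in both dimensions, and for weakly self-avoiding walk at any coupling in dimension three.

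In this paper we prove that the bubble diverges for $d=3,4$, for every strength of the repulsion and every finite range. We do so by showing that a walk whose bubble is finite must be diffusive. Our starting point is the work of Hutchcroft, Michta and Slade \cite{HMS23} on high-dimensional percolation. They control the correlation length by counting \emph{pioneers}, the edges through which a cluster first enters a half-space, and they bound the number of pioneers by reversing the BK inequality up to a diagrammatic error. Their estimate of the error relies on pointwise bounds for critical two-point functions. We have no such bounds, and the main work is to do without them.

\subsection{The models}

Fix $d\ge2$, an integer $R\ge1$, and $\lambda\in(0,1]$. A \emph{walk} of length $|\omega|=n$ is a sequence $\omega=(\omega_0,\dots,\omega_n)$ in $\Z^d$ with $0<\|\omega_{s+1}-\omega_s\|_1\le R$. Its weight is
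\[
K(\omega)=\prod_{0\le s<t\le n}\bigl(1-\lambda\mathbf 1_{\omega_s=\omega_t}\bigr).
\]
The case $R=\lambda=1$ is the usual self-avoiding walk. Apart from the symmetries of the lattice and time reversal, we use two properties of $K$. If $\omega\circ\omega'$ denotes concatenation, then
\begin{equation}\label{e:rep}
K(\omega\circ\omega')\le K(\omega)K(\omega'),
\quad\text{with equality if $\omega'$ avoids $\omega$ at all positive times.}
\end{equation}

Let $c_n(x)$ be the total weight of $n$-step walks from $0$ to $x$, let $c_n=\sum_xc_n(x)$, and let $\mu=\lim c_n^{1/n}$. By submultiplicativity, $c_n\ge\mu^n$. We write $\P_n$ and $\E_n$ for probability and expectation when an $n$-step walk from $0$ is chosen with probability $K(\omega)/c_n$. For $\eps\ge0$, the \emph{two-point function}, \emph{susceptibility} and \emph{bubble diagram} are
\[
G_\eps(x)=\sum_{n\ge0}c_n(x)(\mu e^{\eps})^{-n},\qquad
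\chi_\eps=\sum_xG_\eps(x),\qquad B_\eps=\sum_xG_\eps(x)^2 .
\]
These are decreasing in $\eps$ and finite for $\eps>0$, and $B_\eps\ge1$. The critical point is $\eps=0$, and the bubble condition states that $B_0<\infty$. For $\eps>0$, the \emph{correlation length} $\xi_\eps$ is defined by
\[
\xi_\eps^{-1}=\sup\Bigl\{m\ge0:\ \sum_xG_\eps(x)e^{mx_1}<\infty\Bigr\}.
\]

\noindent\textbf{Notation:} The letters $c,C$ denote positive constants that depend only on $d,R,\lambda$ and may change at each occurrence. We write $a\preceq b$ for $a\le Cb$, and $a\asymp b$ if also $b\preceq a$. Given $B\ge1$, we write $a\leB b$ for $a\le CB^Cb$. The \emph{level} of $y\in\Z^d$ is its first coordinate $y_1$. For $f:\Z^d\to[0,\infty)$ we set $\check f(y)=f(-y)$, write $y_1f$ for the function $y\mapsto y_1f(y)$, and let
\[
f[a,b]=\sum_{y:\,a\le y_1\le b}f(y).
\]
Finally, $r^+=\max\{r,0\}$ and $r^-=\max\{-r,0\}$.

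\subsection{Results in dimensions three and four}

\begin{theorem}\label{thm:div}
If $d\le4$ then $B_0=\infty$. More precisely, there is a $c>0$ such that, for all sufficiently small $\eps>0$,
\[
B_\eps\ge
\begin{cases}
c\,\bigl(\log\frac1\eps\bigr)^{c}&(d\le3),\\[2pt]
c\,\bigl(\log\log\frac1\eps\bigr)^{c}&(d=4).
\end{cases}
\]
\end{theorem}

The critical two-point function is predicted to decay as $\|x\|_\infty^{-(d-2+\eta)}$. The Simon--Lieb argument gives $\eta\le1$, and Theorem~\ref{thm:div} improves this as follows. For $d=4$ the new bound is the predicted value of $\eta$.

\begin{cor}\label{cor:eta}
Let $d\in\{3,4\}$. If $G_0(x)\preceq\|x\|_\infty^{-(d-2+\eta)}$ for all $x\ne0$, then $\eta\le(4-d)/2$.
\end{cor}

\begin{proof}
Removal of the last step of a walk shows that $G_0(0)$ is also finite. Thus $\eta>(4-d)/2$ would imply that $B_0<\infty$.
\end{proof}

The rates in Theorem~\ref{thm:div} should not be sharp: $B_\eps$ is expected to grow as a power of $1/\eps$ for $d=3$ and as $\log(1/\eps)$ for $d=4$. We also do not prove that $\gamma>1$ for $d=3$. The theorem is a consequence of the following inequality, which needs no hypothesis.

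\begin{theorem}\label{thm:xi}
Let $d\ge2$. There is a constant $C$ such that, for every $\eps\in(0,\frac12]$,
\[
\xi_\eps\le\eps^{-1/2}\exp\bigl(CB_\eps^{\,C}\bigr).
\]
\end{theorem}

\subsection{Results under the bubble condition}

The argument of \cite{BFF84} controls the number of walks but says nothing about their shape. Our last theorem shows that the bubble condition also determines the spatial scale. For $n\ge0$ let $P_\eps(n)$ be the sum of $K(\omega)(\mu e^\eps)^{-|\omega|}$ over walks from $0$ that stay in $\{x_1\ge0\}$ and end at level $n$. By reversal and reflection, we may equally sum over walks from $0$ that end at level $n$ and never pass beyond it. This is the analogue of the expected number of pioneers in \cite{HMS23}.

\begin{theorem}\label{thm:mf}
Let $d\ge2$ and suppose that $B_0<\infty$. Then $\sup_nP_0(n)<\infty$, and
\begin{equation}\label{e:mf1}
\xi_\eps\asymp\sum_{n\ge0}P_\eps(n)\asymp\eps^{-1/2}\qquad(0<\eps\le\tfrac12).
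\end{equation}
Moreover, for all $n\ge1$ and $r\ge0$,
\begin{equation}\label{e:mf2}
\E_n\|\omega_n\|_2^2\asymp n\qquad\text{and}\qquad\P_n(\|\omega_n\|_\infty\ge r)\le Ce^{-cr^2/n}.
\end{equation}
\end{theorem}

For the models to which the lace expansion applies, more precise asymptotics are known \cite{HS92,MS93}. In Theorem~\ref{thm:mf} the bubble need only be finite, not small.

\subsection{About the proof}

Cutting a walk at a leftmost point gives $\chi_\eps\le(\sum_nP_\eps(n))^2$. As in \cite{HMS23}, the total number of pioneers $\sum_nP_\eps(n)$ bounds the correlation length from above. If the cut could be reversed up to a constant, we would get $\xi_\eps^2\preceq\chi_\eps$, which is incompatible with a finite bubble for $d\le4$.

The cost of the reversal is a half-space bubble, weighted by the squared distance to the boundary. We can bound this weighted bubble by the ordinary one, but only by using the reversed inequality itself. To break the circle we replace the boundary of the half-space by a \emph{soft wall}, behind which the walk has a fixed and slightly subcritical parameter $\eps_0$. The weight is then negligible on scales below $\xi_{\eps_0}$, so the circular estimate involves only the increment of the bubble beyond that scale. When the increment is small, a continuity argument closes.

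\begin{itemize}
\item In Section~\ref{sec:main} we state our estimate on pioneers for the soft wall, Proposition~\ref{prop:main}, and deduce Theorems~\ref{thm:div}, \ref{thm:xi} and~\ref{thm:mf} from it.
\item In Section~\ref{sec:pioneers} we prove Proposition~\ref{prop:main}. The weighted bubble is bounded in Section~\ref{sec:upper}, and the reversed inequalities are proved in Section~\ref{sec:reverse}.
\end{itemize}

Several ingredients come from earlier work. The use of pioneers, and the passage from a supermultiplicative inequality to a uniform bound in Lemma~\ref{lem:an}, follow \cite{HMS23}. The last-intersection decomposition is the standard route to the inequality of \cite{BFF84}; see \cite[Section~1.5]{MS93}. Cutting at an extreme point is the Wiener--Hopf factorisation for random walk, and its use for self-avoiding walk goes back to Hammersley and Welsh \cite{HW62}. Continuity arguments are familiar from the lace expansion, and were applied to half-space quantities in \cite{DP24}. Panis and Schapira \cite{PS26} reverse the Simon--Lieb inequality for percolation, and use this to compare the susceptibility with the square of the correlation length, assuming $d>6$ and a pointwise two-point estimate. Expansion around a nearly critical parameter appears in \cite{DMPS26}, and Blanc-Renaudie \cite{BR26} uses it to dispense with a small parameter for percolation with $d>6$. As far as we know, the soft wall and the bound on the weighted bubble are new.

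\section{The correlation length and the bubble: Proof of Theorems~\ref{thm:div}, \ref{thm:xi} and~\ref{thm:mf}}
\label{sec:main}

\subsection{Preliminaries}

For $m\ge0$ let
\[
a_n(m)=\mu^{-n}\sum_xc_n(x)e^{mx_1}=\mu^{-n}\sum_xc_n(x)\cosh(mx_1).
\]
This is increasing and log-convex in $m$, and submultiplicative in $n$. Hence the limit
\[
\kappa(m)=\lim_n\tfrac1n\log a_n(m)=\inf_{n\ge1}\tfrac1n\log a_n(m)
\]
exists and is convex and nondecreasing. Also $\kappa(0)=0$ and $m-\log\mu\le\kappa(m)\le Rm$. Since $\sum_xG_\eps(x)e^{mx_1}=\sum_na_n(m)e^{-n\eps}$, we see that $1/\xi_\eps$ is the unique solution of $\kappa(m)=\eps$. By convexity,
\begin{equation}\label{e:convex}
\xi_\eps\text{ is continuous and decreasing, and }\eps\,\xi_\eps\text{ is nondecreasing.}
\end{equation}

We next recall the \emph{last-intersection decomposition}. Let $\omega$ and $\omega'$ be walks from a common vertex $w$ to $x$ and $y$ respectively. Let $t$ be the last time at which $\omega'$ occupies a vertex of $\omega$, let $a=\omega'_t$, and let $s$ be the last time at which $\omega_s=a$. Cutting at times $s$ and $t$ produces two \emph{stems} from $w$ to $a$, and two \emph{tails} from $a$ to $x$ and to $y$. We reverse the first tail and follow it by the second. This gives a walk $\tilde\omega$ from $x$ to $y$, with a distinguished time at which it visits $a$. The pair $(\omega,\omega')$ can be recovered from the stems, $\tilde\omega$, and the distinguished time. By \eqref{e:rep}, $K(\omega)K(\omega')$ is at most $K(\tilde\omega)$ times the product of the weights of the stems.

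\begin{lemma}\label{lem:an}
For all $m\ge0$ and $n\ge0$, we have $e^{n\kappa(m)}\le a_n(m)\le B_{\kappa(m)}e^{n\kappa(m)}$.
\end{lemma}

\begin{proof}
The lower bound holds because $\kappa$ is an infimum. For the upper bound, write $\kappa=\kappa(m)$, assume that $B_\kappa<\infty$, and set $b_n=a_n(m)e^{-n\kappa}$ and $b_n^*=\max_{i\le n}b_i$. Apply the decomposition to pairs of $i$-step walks from $w$ to $0$ and from $w$ to $y$, multiply by $e^{my_1}$, and sum over $w$ and $y$. The result is
\[
b_i^2\le\sum_{s,t\le i}\sum_vc_s(v)c_t(v)(\mu e^\kappa)^{-s-t}\,b_{2i-s-t}\le B_\kappa b_{2i}^* .
\]
Thus $(b_n^*/B_\kappa)^2\le b_{2n}^*/B_\kappa$. If $b_n^*>B_\kappa$ for some $n$, then $b^*$ grows exponentially along the sequence $2^jn$. This is impossible because $b_n^{1/n}\to1$.
\end{proof}

Let $\eps\in(0,\frac12]$. By \eqref{e:convex} and Lemma~\ref{lem:an},
\begin{equation}\label{e:anbd}
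1\le a_n(0)\le a_n\bigl(1/(2\xi_\eps)\bigr)\le a_n(1/\xi_{\eps/2})\le B_{\eps/2}\,e^{n\eps/2}.
\end{equation}
We multiply by $e^{-n\eps}$ and sum over $n$ to obtain
\begin{equation}\label{e:exp}
\frac1\eps\le\chi_\eps\le\frac{4B_{\eps/2}}\eps
\qquad\text{and}\qquad
\sum_xG_\eps(x)\,e^{|x_1|/(2\xi_\eps)}\le\frac{8B_{\eps/2}}\eps .
\end{equation}
By Markov's inequality and symmetry, there is therefore a constant $C_0$ such that
\begin{equation}\label{e:box}
\sum_{\|x\|_\infty>C_0B_{\eps/2}\xi_\eps}G_\eps(x)\le\frac1{100\,\eps}.
\end{equation}

\subsection{Marked pioneers}

Let $0<\eps\le\eps_0\le\frac12$ and put $\beta=e^{\eps_0-\eps}-1\in[0,1]$.

\begin{defn}
A \emph{marked walk} is a pair $\gamma=(\omega,S)$, where $S\subseteq\{0,\dots,|\omega|\}$. Its weight is
\[
\wt(\gamma)=K(\omega)(\mu e^{\eps_0})^{-|\omega|}\beta^{|S|}.
\]
The elements of $S$ are \emph{marks}, and the level of a mark $s$ is the level of $\omega_s$. For $k\in\Z\cup\{\pm\infty\}$, let $\sigma_k(x,y)$ be the total weight of marked walks from $x$ to $y$ whose marks all have level at least $k$. We set $g(y)=\sigma_0(0,y)$.
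\end{defn}

Thus $\sigma_k$ is the two-point function of a walk that has parameter $\eps$ at levels at least $k$ and parameter $\eps_0$ behind this soft wall. It is symmetric in $x,y$ and decreasing in $k$, and
\begin{equation}\label{e:basic}
\sigma_\infty(0,y)=G_{\eps_0}(y),\qquad\sigma_{-\infty}(0,y)=(1+\beta)G_\eps(y),\qquad\sigma_{w_1}(w,y)=g(y-w).
\end{equation}
Call a mark a \emph{pioneer} if no earlier mark has a lower level. The marked walks from $x$ that end with a pioneer at $w$ have total weight $\frac\beta{1+\beta}g(x-w)$, so $\beta g$ counts pioneers. Since a walk that stays in $\{x_1\ge0\}$ may be marked arbitrarily,
\begin{equation}\label{e:Pg}
P_\eps(n)\le g[n,n].
\end{equation}

We say that $\eps_0\in(0,\frac12]$ is \emph{regular} if
\begin{equation}\label{e:regular}
\xi_u\le(\eps_0/u)^{1/d}\,\xi_{\eps_0}\qquad\text{for all }u\in[\eps_0,\tfrac12].
\end{equation}
All of our theorems are deduced from the following proposition.

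\begin{prop}\label{prop:main}
There is a constant $C_1\ge1$ with the following property. Let $0<2\eps_-\le\eps_0<\eps_+\le\frac12$, let $B_{\eps_-/2}\le B<\infty$, and put $\Lambda_0=C_1B^{C_1}$. Suppose that $\eps_0$ is regular and that
\begin{equation}\label{e:alpha}
\alpha:=(\eps_0/\eps_+)^{1/(2d)}+\|G_{\eps_-}-G_{\eps_+}\|_2\le1/\Lambda_0 .
\end{equation}
Then, with $\beta$ and $g$ defined using $\eps=\eps_-$,
\begin{gather}
\sup_{n\in\Z}\beta g[n,n]\le\Lambda_0,\qquad\beta\|g\|_1^2\le\Lambda_0/\eps_-,\label{e:pio}\\
\eps_-^{1/2}\xi_{\eps_-}\le\Lambda_0\,\eps_0^{1/2}\xi_{\eps_0}.\label{e:diff}
\end{gather}
\end{prop}

\subsection{Proof of Theorems~\ref{thm:div} and~\ref{thm:xi}}

\begin{proof}[Proof of Theorem~\ref{thm:xi} given Proposition~\ref{prop:main}]
We may assume that $\eps\le\frac14$. Let $B=B_\eps$ and $\Lambda=(2\Lambda_0)^d$, and consider the continuous function $f(u)=u^{1/2}\xi_u$ on $[2\eps,\frac12]$. Let $N$ be the largest integer for which $f$ takes the value $\Lambda^Nf(\frac12)$. For $0\le j\le N$, let $u_j$ be the largest $u$ with $f(u)=\Lambda^jf(\frac12)$. The $u_j$ decrease, and $f\le f(u_j)$ on $[u_j,\frac12]$. Since $d\ge2$, each $u_j$ is regular. By \eqref{e:convex},
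\[
\Lambda=f(u_{j+1})/f(u_j)\le(u_j/u_{j+1})^{1/2}.
\]

Let $1\le j<N$ and take $(\eps_+,\eps_0,\eps_-)=(u_{j-1},u_j,u_{j+1})$. Since $\Lambda>\Lambda_0$, the conclusion \eqref{e:diff} is false, so the hypothesis \eqref{e:alpha} must be false too. The first term of $\alpha$ is at most $\Lambda^{-1/d}=1/(2\Lambda_0)$, and hence
\[
B_{u_{j+1}}-B_{u_{j-1}}\ge\|G_{u_{j+1}}-G_{u_{j-1}}\|_2^2\ge\frac1{4\Lambda_0^2}.
\]
The left-hand sides sum to at most $2B$, so $N\le1+8B\Lambda_0^2$. Therefore $f(2\eps)\le\Lambda^{N+1}f(\frac12)\le\exp(CB^C)$. The theorem follows because $\xi_\eps\le2\xi_{2\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div} given Theorem~\ref{thm:xi}]
Let $B=B_\eps$. For $j\ge1$ with $2^{-j}\ge2\eps$, let
\[
G^{(j)}(x)=\sum_{2^j\le n<2^{j+1}}c_n(x)(\mu e^\eps)^{-n}.
\]
Then $\|G^{(j)}\|_1\ge2^j/e$ and $G^{(j)}\le e^2G_{2^{-j}}$. By \eqref{e:box}, at least half of the mass of $G^{(j)}$ lies in the box of radius $C_0B\xi_{2^{-j}}$. By Theorem~\ref{thm:xi}, this radius is at most $2^{j/2}\exp(CB^C)$. The Cauchy--Schwarz inequality now gives
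\[
B\ge\sum_j\|G^{(j)}\|_2^2\ge\exp(-CB^C)\sum_{1\le j\le\log_2(1/(2\eps))}2^{j(2-d/2)} .
\]
For small $\eps$, the last sum is at least $c\eps^{-1/2}$ if $d\le3$ and at least $c\log(1/\eps)$ if $d=4$. This proves the stated bounds, and $B_0\ge B_\eps$ for every $\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mf}}

\begin{proof}[Proof of Theorem~\ref{thm:mf} given Proposition~\ref{prop:main}]
Here $B=B_0$ is a constant. By \eqref{e:exp}, \eqref{e:box} and Cauchy--Schwarz, $\eps^{-1}\preceq\xi_\eps^{d/2}$. Hence $\eps^{1/d}\xi_\eps\to\infty$ as $\eps\downarrow0$, and so there are arbitrarily small regular values of $\eps_0$. Choose $\eps_+$ with $\|G_0-G_{\eps_+}\|_2\le1/(2\Lambda_0)$, and then a regular $\eps_0$ with $(\eps_0/\eps_+)^{1/(2d)}\le1/(2\Lambda_0)$. These are constants from now on.

Proposition~\ref{prop:main} applies to every $\eps_-\le\eps_0/2$, and for these $\beta\ge\eps_0/2$. By \eqref{e:Pg} and monotonicity in $\eps$, we conclude that for $\eps\in(0,\frac12]$
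\[
\sup_nP_0(n)\preceq1,\qquad\sum_nP_\eps(n)\preceq\eps^{-1/2},\qquad\xi_\eps\preceq\eps^{-1/2}.
\]
Set $P_\eps(n)=0$ for $n<0$. Cutting a walk at a leftmost point gives
\[
G_\eps[r,r]\le\sum_nP_\eps(n)P_\eps(n+r)\preceq\eps^{-1/2}\qquad(r\in\Z).
\]
Summation of the first inequality over $r$ yields $\eps^{-1}\le\chi_\eps\le(\sum_nP_\eps(n))^2$. Summation of the second over $|r|\le C_0B\xi_\eps$ yields, by \eqref{e:box}, $\eps^{-1}\preceq\xi_\eps\eps^{-1/2}$. This proves \eqref{e:mf1}.

It follows that $\kappa(m)\asymp m^2$ for $0\le m\le1$. Let $X$ be the level of $\omega_n$. Since $\E_ne^{mX}=a_n(m)/a_n(0)$, Lemma~\ref{lem:an} gives
\[
B^{-1}e^{cm^2n}\le\E_ne^{mX}\le Be^{Cm^2n}\qquad(0\le m\le1),
\]
where we may take $C\ge R$. For $r\le Rn$, Markov's inequality with $m=r/(2Cn)$ gives the tail bound in \eqref{e:mf2}, and for $r>Rn$ that bound is trivial. The upper bound on the second moment follows. For the lower bound, fix $b$ with $B^{-1}e^{cb^2}\ge2$ and take $m=bn^{-1/2}$. If $n\ge4b^2$ then
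\[
1\le\E_n[e^{mX}-1]\le m\,(\E_nX^2)^{1/2}(\E_ne^{2m|X|})^{1/2}\preceq n^{-1/2}(\E_nX^2)^{1/2}.
\]
The finitely many remaining values of $n$ only affect the constant.
\end{proof}

\section{Counting marked pioneers: Proof of Proposition~\ref{prop:main}}
\label{sec:pioneers}

Throughout this section $\eps_-,\eps_0,\eps_+,B$ are as in Proposition~\ref{prop:main}, and the constant $C_1$ in \eqref{e:alpha} is taken as large as required. No other constant depends on $C_1$. We write $\xi=\xi_{\eps_0}$ and $L=\lfloor\xi/4\rfloor$. Since $2\eps_0\le\eps_0/\eps_+\le\alpha^{2d}$, regularity gives
\begin{equation}\label{e:xilarge}
\xi\ge\alpha^{-2}\xi_{1/2}.
\end{equation}
We may therefore assume that $2^d\eps_0\le\frac12$ and $1\le\xi/8\le L$.

The parameter $\eps$ in the definition of $\beta,\sigma_k,g$ will range over $[\eps_-,\eps_0]$. By \eqref{e:exp} and \eqref{e:basic},
\[
\beta\le2\eps_0\le\alpha,\qquad\beta\chi_{\eps_0}\le8B,\qquad\sum_w\sigma_k(w,a)\sigma_{k'}(w,a)\le4B
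\]
for all $k,k',a$. We also use the functions
\[
\Gamma=\mathbf 1_{\{0\}}+\beta g,\qquad J(y)=y_1^-g(y),\qquad\Delta=(1+\beta)G_\eps-G_{\eps_0}.
\]
Here $\Delta(y)$ is the total weight of the walks from $0$ to $y$ that have at least one mark, and
\begin{equation}\label{e:Delta}
\|\Delta\|_2\le\|G_\eps-G_{\eps_0}\|_2+\beta\|G_\eps\|_2\leB\alpha .
\end{equation}

\subsection{Preliminaries}

The first lemma collects the upper bounds that come from cutting a walk at a mark.

\begin{lemma}\label{lem:cuts}
For $-\infty\le k<k'\le\infty$,
\begin{align}
\sigma_k(x,y)&\le\sigma_{k'}(x,y)+\beta\sum_{k\le w_1<k'}g(x-w)\,g(y-w),\label{e:low}\\
\sigma_k(x,y)&\le\sigma_{k'}(x,y)+\beta\sum_{k\le w_1<k'}\sigma_{k'}(x,w)\,\sigma_k(w,y).\label{e:first}
\end{align}
In addition, for every integer $\ell$ with $1\le\ell\le y_1$,
\begin{equation}\label{e:cross}
\ell\,g(y)\le\sum_{w_1<\ell}\ \sum_{v_1>0}\Gamma(w)\,J(w-v)\,\Gamma(y-v).
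\end{equation}
\end{lemma}

\begin{proof}
A walk counted by $\sigma_k-\sigma_{k'}$ has a mark below level $k'$. We cut it at such a mark, remove that mark, and apply \eqref{e:rep}. A mark of lowest level gives \eqref{e:low}, and the first mark below level $k'$ gives \eqref{e:first}.

Let $1\le k\le\ell$. By \eqref{e:first} applied to $\sigma_0(y,0)$, and by \eqref{e:low} with $k'=\infty$,
\[
g(y)\le\sum_{w_1<k}\Gamma(w)\sigma_k(w,y)
\qquad\text{and}\qquad
\sigma_k(w,y)\le\sum_{v_1\ge k}g(w-v)\Gamma(y-v).
\]
In the second bound, the term $G_{\eps_0}(w-y)\le g(w-y)$ has been included in the summand $v=y$, which is allowed since $y_1\ge k$. We combine the two bounds and sum over $k$. At most $(w_1-v_1)^-$ values of $k$ satisfy $w_1<k\le v_1$, and \eqref{e:cross} follows.
\end{proof}

The second lemma contains all that we need from regularity.

\begin{lemma}\label{lem:regular}
There is an integer $D\leB1$ such that
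\begin{equation}\label{e:jump}
G_{\eps_0}[-DL,-4L]\ge\chi_{\eps_0}/D .
\end{equation}
Also,
\begin{equation}\label{e:wb0}
\|y_1G_{\eps_0}\|_2\leB\alpha L .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=1/\xi$. Then $\kappa(m)=\eps_0$, and \eqref{e:regular} with $u=2^d\eps_0$ gives $\kappa(2m)\le2^d\eps_0$. Let $t=2\log(2eB)$ and suppose that $t\le n\eps_0\le2t$. By Lemma~\ref{lem:an}, $a_n(m)\ge e^{n\eps_0}$ and $a_n(2m)\le Be^{2^dn\eps_0}\leB1$. By \eqref{e:anbd}, the points with $x_1\le\xi$ contribute at most $eBe^{n\eps_0/2}\le\frac12e^{n\eps_0}$ to $a_n(m)$. Hence, by Cauchy--Schwarz,
\[
\tfrac14\le a_n(2m)\sum_{x_1>\xi}c_n(x)\mu^{-n}\leB\sum_{x_1>\xi}c_n(x)(\mu e^{\eps_0})^{-n}.
\]
There are at least $1/\eps_0$ such values of $n$. Summation over them and reflection give $\chi_{\eps_0}\leB G_{\eps_0}[-\infty,-4L]$. On the other hand, \eqref{e:exp} gives $G_{\eps_0}[-\infty,-DL]\le8B\chi_{\eps_0}e^{-D/16}$. This proves \eqref{e:jump} for a suitable $D\leB1$.

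For \eqref{e:wb0}, let $h_u(y)=|y_1|G_u(y)$. Cutting a walk at each of its times shows that $-\partial_uG_u\le G_u*G_u$. With the triangle inequality for $|y_1|$, this gives
\begin{equation}\label{e:int}
\|h_{\eps_0}\|_2\le\|h_{1/2}\|_2+2\int_{\eps_0}^{1/2}\|h_u*G_u\|_2\,du .
\end{equation}
The first term is a constant, so it is $\preceq\alpha\xi$ by \eqref{e:xilarge}. By \eqref{e:exp} and \eqref{e:regular}, $\|h_u\|_1\leB\xi(\eps_0/u)^{1/d}/u$, and therefore
\begin{equation}\label{e:int2}
\int_{u'}^{1/2}\|h_u\|_1\,du\leB\xi\,(\eps_0/u')^{1/d}\qquad(\eps_0\le u'\le\tfrac12).
\end{equation}
Since $\|h_u*G_u\|_2\le B^{1/2}\|h_u\|_1$, we obtain the preliminary bound $\|h_{\eps_0}\|_2\leB\xi$.

To improve it, take $u'=(\eps_0\eps_+)^{1/2}$. By \eqref{e:int2}, the range $u\ge u'$ contributes $\leB\alpha\xi$ to \eqref{e:int}. For $u\le u'$ we write $G_u=G_{\eps_+}+(G_u-G_{\eps_+})$ and apply Young's inequality to each part:
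\[
\|h_u*G_u\|_2\le\chi_{\eps_+}\|h_{\eps_0}\|_2+\alpha\|h_u\|_1\leB\xi/\eps_++\alpha\|h_u\|_1 .
\]
The integral of this over $[\eps_0,u']$ is $\leB\xi u'/\eps_++\alpha\xi\le2\alpha\xi$, and the proof is complete.
\end{proof}

\subsection{The continuity argument}

We follow two quantities as $\eps$ decreases from $\eps_0$ to $\eps_-$, namely
\[
T=\sup_{x\in\Z^d,\,k\in\Z}\ \beta\sum_{k\le w_1\le k+L}\sigma_k(x,w)
\qquad\text{and}\qquad
U=\|\beta\,g*\check g\|_2 .
\]
Let $M=32B^2D+1$, so that $M\leB1$. The next lemma records the consequences of a bound on $T$. Its last inequality is the bound on the weighted bubble.

\begin{lemma}\label{lem:upper}
Suppose that $T\le2M$. Then, for all $k,r\in\Z$ and $x\in\Z^d$,
\begin{align}
\beta g[r,r+L]&\le T,\label{e:a}\\
\beta\sum_{y_1\le0}e^{|y_1|/(3\xi)}g(y)&\leB1,\label{e:b}\\
\beta\sum_{r\le y_1-k\le r+L}\sigma_k(x,y)&\leB1+r^+/L,\label{e:c}\\
\|y_1g\|_2&\leB(\alpha+U)L.\label{e:d}
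\end{align}
\end{lemma}

The following lemma improves the bound on $T$ and reverses the cut at the lowest mark.

\begin{lemma}\label{lem:improve}
There exists $\Lambda_1$ with $1\le\Lambda_1\leB1$ such that the following holds. If $T\le2M$ and $\alpha+U\le1/\Lambda_1$, then $T\le M$ and, for every summable $F:\Z^d\to[0,\infty)$,
\begin{equation}\label{e:WH}
\beta\|\check g*F\|_2^2\leB\sum_{x,y}F(x)\Delta(y-x)F(y).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main} given Lemmas~\ref{lem:upper} and~\ref{lem:improve}]
Suppose that the hypotheses of Lemma~\ref{lem:improve} hold. We multiply \eqref{e:WH} by $\beta$ and take $F=g$, to get
\[
U^2\leB\sum_y\Delta(y)\,\beta(g*\check g)(y)\le\|\Delta\|_2\,U .
\]
Thus $U\leB\alpha$ by \eqref{e:Delta}. If $C_1$ is large enough, we therefore have the implication
\[
T\le2M\ \text{ and }\ U\le\frac1{2\Lambda_1}\qquad\Longrightarrow\qquad T\le M\ \text{ and }\ U\le\frac1{4\Lambda_1}.
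\]
Both $T$ and $U$ vanish at $\eps=\eps_0$. They are continuous in $\eps$: the weight of each marked walk is monotone in $\eps$, so a change in $\eps$ alters $\sigma_k(x,\cdot)$ in $\ell^1$ norm by at most the change in $(1+\beta)\chi_\eps$, uniformly in $x$ and $k$. Hence the improved bounds hold for all $\eps\in[\eps_-,\eps_0]$.

From now on $\eps=\eps_-$. The first bound in \eqref{e:pio} follows from \eqref{e:a}. For the second, we take $F$ in \eqref{e:WH} to be the indicator of a box, divide by the volume, and let the box grow. This gives $\beta\|g\|_1^2\leB\|\Delta\|_1\le2\chi_\eps\leB1/\eps$. In particular,
\begin{equation}\label{e:Gamma}
\|\Gamma\|_1\leB(\eps_0/\eps)^{1/2}.
\end{equation}

It remains to prove \eqref{e:diff}. Let $\ell\ge4\xi$ be an integer. By \eqref{e:b}, $\beta\sum_yJ(y)e^{|y_1|/\ell}\leB L$. For $r\ge\ell$ consider the finite sum $A_r=\sum_{y_1\le r}\Gamma(y)e^{y_1/\ell}$. The terms with $y_1<\ell$ contribute at most $e\|\Gamma\|_1$. To the others we apply \eqref{e:cross}, writing $y_1=w_1+(v_1-w_1)+(y_1-v_1)$ and noting that $w_1<\ell$ and $y_1-v_1\le r$. This yields
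\[
A_r\le e\|\Gamma\|_1+CB^C\,\frac{L\|\Gamma\|_1}\ell\,A_r .
\]
We can choose $\ell\leB\xi\|\Gamma\|_1$ so that the coefficient of $A_r$ on the right is at most $\frac12$. Letting $r\to\infty$ shows that $\sum_yg(y)e^{y_1/\ell}<\infty$. Also $\sum_yg(y)e^{-y_1/\ell}<\infty$ by \eqref{e:b}. By \eqref{e:low} with $k=-\infty$ and $k'=\infty$, we have $G_\eps\le G_{\eps_0}+\beta\,\check g*g$. It follows that $\sum_yG_\eps(y)e^{y_1/\ell}<\infty$, so $\xi_\eps\le\ell$. With \eqref{e:Gamma}, this proves \eqref{e:diff}.
\end{proof}

\subsection{The weighted bubble: Proof of Lemma~\ref{lem:upper}}
\label{sec:upper}

\begin{proof}[Proof of \eqref{e:a}--\eqref{e:c}]
If $w_1\ge k$ then $g(-w)=\sigma_{w_1}(0,w)\le\sigma_k(0,w)$. Summation over $k\le w_1\le k+L$ with $k=-r-L$ gives \eqref{e:a}.

By \eqref{e:first} applied to $\sigma_0(y,0)$ with $k'=\infty$,
\begin{equation}\label{e:last}
g(y)\le\sum_{w_1\ge0}\Gamma(w)\,G_{\eps_0}(y-w).
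\end{equation}
If $y_1\le0\le w_1$ and $u=y-w$, then both $|y_1|$ and $w_1$ are at most $|u_1|$. By \eqref{e:a}, the left-hand side of \eqref{e:b} is therefore at most
\[
\beta\sum_uG_{\eps_0}(u)\,e^{|u_1|/(3\xi)}\bigl(1+T(1+|u_1|/L)\bigr),
\]
and this is $\leB\beta/\eps_0\le2$ by \eqref{e:exp}. This proves \eqref{e:b}. Together, \eqref{e:a} and \eqref{e:b} give
\begin{equation}\label{e:V}
\beta g[-\infty,r]\leB1+r^+/L .
\end{equation}

For \eqref{e:c}, we use \eqref{e:low} with $k'=\infty$ and group the vertices $w$ according to the integer $n\ge0$ with $nL\le w_1-k<(n+1)L$. By \eqref{e:a}, the sum of $\beta g(x-w)$ over each group is at most $T$. The left-hand side of \eqref{e:c} is thus at most
\[
\beta\chi_{\eps_0}+T\sum_{n\ge0}\beta g\bigl[r-(n+1)L,\ r-(n-1)L\bigr]\le8B+3T\beta g[-\infty,r+L],
\]
and \eqref{e:V} completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{e:d}]
We first claim that every summable $f\ge0$ satisfies
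\begin{equation}\label{e:interp}
\|\Gamma*f\|_2\le\|\Gamma*\Gamma*f\|_2\le3\|f\|_2+3\beta\|f\|_1U .
\end{equation}
The first inequality holds pointwise. For the second, note that $\beta g*\check g$ has Fourier transform $\beta|\hat g|^2$, whose $L^2$ norm is $U$ when the dual torus is given its probability measure. By Parseval's identity and the bound $|\hat f|\le\|f\|_1$,
\[
\|\beta^2g*g*f\|_2\le\beta\|f\|_1U,
\qquad
\|\beta g*f\|_2^2\le\beta\|f\|_1\int\beta|\hat g|^2|\hat f|\le\beta\|f\|_1U\,\|f\|_2 .
\]
Expansion of $\Gamma*\Gamma$ now gives \eqref{e:interp}.

Let $h(y)=|y_1|G_{\eps_0}(y)$. By \eqref{e:last}, $J\le\Gamma*h$. We have $\beta\|h\|_1\leB L$ by \eqref{e:exp}, and $\|h\|_2\leB\alpha L$ by \eqref{e:wb0}. Hence \eqref{e:interp} gives $\|J\|_2\leB(\alpha+U)L$, which is the required bound on negative levels.

On positive levels, \eqref{e:cross} with $\ell=y_1$ gives $y_1^+g(y)\le(\Gamma*\Gamma*\check J)(y)$. Since $\beta\|J\|_1\leB L$ by \eqref{e:b}, a second application of \eqref{e:interp} completes the proof.
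\end{proof}

\subsection{Reversing the cuts: Proof of Lemma~\ref{lem:improve}}
\label{sec:reverse}

We assume that $T\le2M$, so that Lemma~\ref{lem:upper} applies, and that $\beta>0$, since otherwise there is nothing to prove. Let $Q_a^{k,k'}(x,y)$ be the sum of $\wt(\gamma)$ over pairs $(\gamma,s)$ such that:
\begin{itemize}
\item $\gamma=(\omega,S)$ is a marked walk from $x$ to $y$, and $s\in S$ satisfies $\omega_s=a$;
\item the marks before $s$ have level at least $k$, and the marks after $s$ have level at least $k'$.
\end{itemize}

\begin{lemma}\label{lem:Q}
For all $k,k'\in\Z\cup\{\pm\infty\}$ and $a,w,x,y\in\Z^d$,
\begin{align}
Q_a^{k,k'}(x,y)&\le\beta\,\sigma_k(a,x)\,\sigma_{k'}(a,y),\label{e:Qup}\\
\beta\,\sigma_k(w,x)\,\sigma_{k'}(w,y)&\le\sum_a\sigma_k(w,a)\,\sigma_{k'}(w,a)\,Q_a^{k,k'}(x,y).\label{e:Qlow}
\end{align}
\end{lemma}

\begin{proof}
Cutting at $s$ gives \eqref{e:Qup}. For \eqref{e:Qlow}, we apply the last-intersection decomposition to a pair of marked walks from $w$ to $x$ and to $y$. Any marks at the two cutting times are given to the stems. The distinguished time of $\tilde\omega$ is then unmarked, and we mark it, which accounts for the factor $\beta$. The stems are counted by $\sigma_k(w,a)$ and $\sigma_{k'}(w,a)$, the joined walk is counted by $Q_a^{k,k'}(x,y)$, and the map is injective.
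\end{proof}

We apply \eqref{e:Qlow} three times. In each case, the terms with $a$ not too far in level from $w$ are controlled by counting the choices of the distinguished mark. The other terms are shown to be small using \eqref{e:Qup}.

\begin{proof}[Proof that $T\le M$]
\emph{Step 1: behind the wall.} Let $W_k=\{w:k-DL\le w_1\le k-L\}$. We claim that, for all $x\in\Z^d$ and $k\in\Z$,
\begin{equation}\label{e:kill}
\beta\sum_{w\in W_k}\sigma_k(x,w)\le4B+CB^C(\alpha+U).
\end{equation}
Take $k'=-\infty$ in \eqref{e:Qlow}, and sum over $w\in W_k$ and $y\in\Z^d$. The left-hand side becomes the left-hand side of \eqref{e:kill} multiplied by $\tilde\chi=(1+\beta)\chi_\eps$.

If $a_1<k$, the distinguished mark is the first mark below level $k$, so it is determined by the marked walk. Hence $\sum_{a_1<k}Q_a^{k,-\infty}(x,y)\le\sigma_{-\infty}(x,y)$, and these terms contribute at most $4B\tilde\chi$.

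If $a_1\ge k$, then $v=a-w$ satisfies $v_1\ge L$, and $\sigma_k(w,a)\le g(v)$ because $w_1\le k$. By \eqref{e:Qup}, \eqref{e:c} and \eqref{e:d}, these terms contribute at most
\[
2\tilde\chi\sum_{v_1\ge L}g(v)G_\eps(v)\,\beta\sum_{w\in W_k}\sigma_k(x,w+v)
\leB\tilde\chi\sum_{v_1\ge L}\frac{v_1}L\,g(v)G_\eps(v)\leB\tilde\chi\,(\alpha+U).
\]
This proves \eqref{e:kill}.

\smallskip\noindent
\emph{Step 2: in front of the wall.} If $\eps\ge\eps_0/2$, then $\beta\le\eps_0$ and \eqref{e:exp} gives $T\le2\beta\chi_\eps\le16B\le M$. We may thus assume that $\eps<\eps_0/2$, in which case $\beta\chi_{\eps_0}\ge\frac12$.

Take $k'=\infty$ in \eqref{e:Qlow}, and sum over $w$ with $k\le w_1\le k+L$ and over $y\in W_{k-L}$. For each such $w$, \eqref{e:jump} shows that $\sum_{y\in W_{k-L}}G_{\eps_0}(y-w)\ge\chi_{\eps_0}/D$. So the left-hand side is at least
\[
\frac{\chi_{\eps_0}}D\,\beta\sum_{k\le w_1\le k+L}\sigma_k(x,w).
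\]
On the right-hand side the distinguished mark is now the last mark. Hence $\sum_{a_1\ge k-L}Q_a^{k,\infty}(x,y)\le\sigma_{k-L}(x,y)$. By \eqref{e:kill}, the terms with $a_1\ge k-L$ contribute at most
\[
\frac{4B}\beta\bigl(4B+CB^C(\alpha+U)\bigr).
\]
In the remaining terms $v=a-w$ satisfies $v_1<-L$. By \eqref{e:Qup}, \eqref{e:c} and \eqref{e:wb0}, they contribute at most
\[
2\chi_{\eps_0}\sum_{v_1<-L}G_\eps(v)G_{\eps_0}(v)\,\beta\sum_{k\le w_1\le k+L}\sigma_k(x,w+v)
\leB\chi_{\eps_0}\frac{\|y_1G_{\eps_0}\|_2}L\leB\chi_{\eps_0}\alpha .
\]
We divide by $\chi_{\eps_0}/D$ and take the supremum over $x$ and $k$. The result is $T\le32B^2D+CB^C(\alpha+U)$, which is at most $M$ for a suitable $\Lambda_1\leB1$.
\end{proof}

\begin{proof}[Proof of \eqref{e:WH}]
For $r\in\Z$ define
\[
\Phi_r(a)=\sum_y\sigma_{a_1-r}(a,y)F(y),\qquad
Z(r)=\sum_{a,x,y}F(x)\,Q_a^{a_1-r,\,a_1-r}(x,y)\,F(y).
\]
Then $\Phi_0=\check g*F$, and $Z$ is increasing in $r$. Write $I=\beta\|\Phi_0\|_2^2$, which is finite. For $r\ge1$, \eqref{e:low} gives
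\[
\Phi_r(a)\le\Phi_0(a)+\beta\sum_{a_1-r\le w_1<a_1}g(a-w)\Phi_0(w).
\]
By Young's inequality and \eqref{e:V}, followed by \eqref{e:Qup}, we obtain
\begin{equation}\label{e:Z}
Z(r)\le\beta\|\Phi_r\|_2^2\leB(1+r/L)^2\,I\qquad(r\ge1).
\end{equation}
Now take $k=k'=w_1$ in \eqref{e:Qlow}, multiply by $F(x)F(y)$, and sum over $w,x,y$. With $v=a-w$, this gives
\begin{equation}\label{e:I}
I\le\sum_vg(v)^2Z(v_1)\le4B\,Z(L)+CB^C(\alpha+U)^2I,
\end{equation}
where we used \eqref{e:Z} and \eqref{e:d} for the terms with $v_1>L$.

It remains to bound $Z(L)$. For a marked walk $\gamma$ from $x$ to $y$, let $\nu(\gamma)=F(x)\wt(\gamma)F(y)$. Let $N(\gamma)$ be the number of marks whose level exceeds that of a lowest mark by at most $L$, with $N=0$ if there are no marks. Then
\[
Z(L)=\sum_\gamma\nu(\gamma)N(\gamma)
\qquad\text{and}\qquad
\sum_{\gamma:\,N(\gamma)\ge1}\nu(\gamma)=\sum_{x,y}F(x)\Delta(y-x)F(y).
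\]
Consider two of the marks counted by $N$, located in order at $a$ and $a+u$. Then $|u_1|\le L$, and every mark has level at least $\max\{a_1,a_1+u_1\}-L$. We cut at both marks and use Cauchy--Schwarz, \eqref{e:c} and \eqref{e:Z} to see that
\[
\sum_\gamma\nu(\gamma)N(\gamma)(N(\gamma)-1)
\le2\beta^2\sum_a\sum_{|u_1|\le L}\Phi_L(a)\,\sigma_{-L}(0,u)\,\Phi_L(a+u)\leB\beta\|\Phi_L\|_2^2\leB I .
\]
For every integer $j\ge1$ we have $N\le j\mathbf 1_{N\ge1}+N(N-1)/j$. Insertion of this into \eqref{e:I} yields
\[
I\le4Bj\sum_{x,y}F(x)\Delta(y-x)F(y)+CB^C\Bigl(\frac1j+(\alpha+U)^2\Bigr)I .
\]
We choose $j\leB1$, and increase $\Lambda_1\leB1$ if necessary, so that the last term is at most $I/2$. This proves \eqref{e:WH}, and completes the proof of Lemma~\ref{lem:improve}.
\end{proof}

\end{document}
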